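\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Clo}{Clo}
\DeclareMathOperator{\proj}{pr}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Lin}{Lin}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}{Step}

\begin{document}

\title{The CSP dichotomy for constraints given by oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of Bulatov and Zhuk, the Constraint Satisfaction Problem over a finite or infinite language on a finite set $A$ is tractable if the language has a weak near-unanimity polymorphism, and NP-complete otherwise. For infinite languages the theorem assumes that every relation is given by the table of its tuples. We remove this assumption. Our algorithm only asks whether a constraint relation meets a given product of subsets of $A$, and it needs $O(N^{3|A|})$ such queries, where $N$ is the total length of the constraint scopes. Hence the dichotomy holds for relations given by automata, decision diagrams, context-free grammars, or DNNF circuits. In particular, this settles the dichotomy question for automatic constraint satisfaction. We also show that exponentially many queries are needed for the invariant relations of any clone without a weak near-unanimity operation.
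\end{abstract}

\section{Introduction}

An instance of the \emph{Constraint Satisfaction Problem (CSP)} over a finite set $A$ consists of finitely many variables and finitely many \emph{constraints}. A constraint is a pair $((x_1,\dots,x_n),\rho)$, where the tuple of variables $(x_1,\dots,x_n)$ is its \emph{scope} and $\rho\subseteq A^n$ is its \emph{relation}. A \emph{solution} is a mapping from the variables to $A$ that sends every scope into the corresponding relation. The \emph{length} $N$ of an instance is the sum of the lengths of its scopes; it does not depend on the number of tuples in the relations. We assume that the scopes are nonempty and that every variable occurs in one of them.

For a set $\Gamma$ of relations on $A$, called a \emph{constraint language}, $\CSP(\Gamma)$ asks whether an instance with relations from $\Gamma$ has a solution. Feder and Vardi \cite{FV} conjectured that this problem is always in P or NP-complete. The borderline is described by \emph{weak near-unanimity operations (WNU)}, that is, operations $w$ of arity at least 2 with
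$$w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y).$$

\begin{thm}[\cite{Bulatov,ZhukJACM,ZhukInf}]\label{known}
Let $\Gamma$ be a finite or infinite constraint language on a finite set, and let the relations of an instance be given by the tables of their tuples. If a WNU preserves $\Gamma$, then $\CSP(\Gamma)$ is in P. If no WNU preserves $\Gamma$, then $\CSP(\Gamma)$ is NP-complete.
\end{thm}

For infinite languages the assumption about tables is a real restriction. A Horn clause or a linear equation in $n$ variables has a short description but exponentially many tuples. Zhuk's algorithm for infinite languages \cite{ZhukInf} relies on the size of the tables: it computes parallelogram closures tuple by tuple, and this takes polynomial time because the table of an essential relation preserved by an idempotent WNU is exponential in its arity.

The systematic study of the CSP with succinctly given relations was started by Chen and Grohe \cite{CG}, who considered unions of products and decision diagrams. Recently Gong, Wang, Khoussainov, and Bulatov \cite{Aut} introduced the \emph{automatic CSP}, where the relation of arity $n$ consists of the words of length $n$ accepted by a finite automaton. They proved a dichotomy for $|A|=2$ and tractability for several classes of polymorphisms, such as affine and near-unanimity operations, and they asked whether the dichotomy holds for every automaton. Kalampakas \cite{Kal} then proved tractability for automata whose relations are preserved by an edge operation, which includes the Mal'tsev case. To our knowledge these are the strongest earlier results. They leave cases open already on three elements, for example the WNU that equals $x+y+z \pmod 2$ on $\{0,1\}$ and returns $2$ whenever some argument is $2$.

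In this paper we treat every WNU, and we need no description of the relations at all. A \emph{list oracle} for $\rho\subseteq A^n$ receives sets $B_1,\dots,B_n\subseteq A$ and tells whether
$$\rho\cap(B_1\times\dots\times B_n)\neq\varnothing .$$

\begin{thm}\label{main}
For every finite set $A$ there is a deterministic algorithm with the following property. Given an instance of length $N$ over $A$ whose relations are presented by list oracles and are preserved by a common WNU, it finds a solution or reports that there is none. It makes $O(N^{3|A|})$ queries and $O(N^{3|A|+c})$ other steps. Here $c$ is an absolute constant, the implied constants depend only on $A$, and the WNU is not a part of the input.
\end{thm}

An \emph{encoding} of $\Gamma$ gives every relation of $\Gamma$ one or more codes, so that a code and the arity determine the relation. We call an encoding \emph{admissible} if list queries can be answered in time polynomial in the arity and the length of the code.

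\begin{thm}\label{dichotomy}
Let $\Gamma$ be a finite or infinite constraint language on a finite set, and let the relations of an instance be given in an admissible encoding. If a WNU preserves $\Gamma$, then $\CSP(\Gamma)$ is in P. If no WNU preserves $\Gamma$, then $\CSP(\Gamma)$ is NP-complete. Tables, unions of products, decision diagrams, nondeterministic finite automata, context-free grammars, and DNNF circuits are admissible.
\end{thm}

The case of tables is Theorem~\ref{known}, and the case of automata answers the question of \cite{Aut}. For oracles the hardness side needs no complexity assumption.

\begin{thm}\label{lower}
Let $F$ be a set of operations on a finite set $A$ that does not generate a WNU. Suppose a deterministic algorithm with list oracles decides all instances consisting of two constraints that have arity at most $n+|A|$ and are preserved by $F$. Then it makes at least $2^n$ queries on one of them.
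\end{thm}

Our algorithm follows the plan of Zhuk's algorithm, and its correctness rests on structural theorems from \cite{ZhukJACM}, which we quote. The new point is that the constraints of the input never have to be weakened. We give every constraint its own copies of the variables and weaken only the equalities between a variable and its copies. Theorem~\ref{hyperplane} shows that this still produces the linear equations the algorithm needs. As a by-product, the depth of the recursion is less than $|A|$, while the bound in \cite{ZhukInf} is $2^{|A|^2}$. The exponent in Theorem~\ref{main} still grows with $|A|$, so we do not obtain an algorithm that is polynomial in the size of the domain (see \cite{BHZ} for this open problem).

Section~\ref{Defs} contains the definitions. Section~\ref{Alg} describes the algorithm for a fixed WNU, and Section~\ref{Corr} proves that it is correct. In Section~\ref{Final} we derive Theorems~\ref{main} and~\ref{dichotomy} and prove Theorem~\ref{lower}.

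\section{Definitions}\label{Defs}

We mostly use the terminology of \cite{ZhukJACM,ZhukInf}. We write $\Clo(F)$ for the clone generated by $F$. A WNU $w$ is \emph{special} if it is idempotent and satisfies $w(x,\dots,x,w(x,\dots,x,y))=w(x,\dots,x,y)$. Every idempotent WNU on a finite set generates a special one \cite[Lemma 4.7]{MM}. Until Section~\ref{Final} we fix a special WNU $w$ of arity $m$ on $A$, and the constants in $O(\cdot)$ may depend on $(A;w)$.

\medskip
\textbf{Algebras.}
Every variable $x$ has its own domain $D_x$, which is a quotient of a subalgebra of $(A;w)$. There are finitely many such algebras up to isomorphism, so all information about them can be built into the algorithm. By idempotence each of them embeds into the product of all of them, so results stated for subalgebras of one finite algebra apply to our domains. All relations are assumed to be preserved by $w$. Singletons and blocks of congruences are subuniverses.

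A subuniverse is \emph{nontrivial} if it is nonempty and proper. A congruence is \emph{proper} if it has more than one block, and \emph{maximal} if it is maximal among the proper ones. A subuniverse $B$ of $D$ is \emph{binary absorbing} if $f(B,D)\cup f(D,B)\subseteq B$ for some binary term operation $f$. It is a \emph{center} if $B=\{a\mid \{a\}\times E\subseteq R\}$, where $E$ is a finite algebra with an $m$-ary special WNU and without nontrivial binary absorbing subuniverses, and $R$ is a subdirect subuniverse of $D\times E$. An algebra is \emph{polynomially complete} if its operations and the constants generate all operations on its universe.

\medskip
\textbf{Linear algebras.}
A \emph{linear} algebra is an idempotent algebra isomorphic to $(\mathbb Z_{p_1}\times\dots\times\mathbb Z_{p_s};x_1+\dots+x_m)$, where $s\ge 0$ and the $p_i$ are primes. We fix such an isomorphism and use the group notation. Here $m\equiv1\pmod{p_i}$, so $w(x,y,\dots,y,z)=x-y+z$. Hence the nonempty subuniverses are the cosets of subgroups; we call them \emph{affine subspaces}. A \emph{hyperplane} of an affine subspace $V$ is an affine subspace $W\subseteq V$ such that $|V|/|W|$ is prime. Products, subalgebras, and quotients of linear algebras are linear. Therefore every domain $D_x$ has a least congruence $\lambda_x$ such that $L_x=D_x/\lambda_x$ is linear.

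\medskip
\textbf{Relations.}
A relation is \emph{subdirect} if its projection onto every coordinate is the whole domain. A relation $\rho$ has the \emph{parallelogram property} if, for every splitting of its coordinates into two groups, $(\mathbf a,\mathbf b'),(\mathbf a',\mathbf b),(\mathbf a',\mathbf b')\in\rho$ implies $(\mathbf a,\mathbf b)\in\rho$. A reflexive binary relation with this property is a congruence. A relation is \emph{critical} if it has no dummy coordinates and is not an intersection of strictly larger subuniverses.

For a constraint $C$ and its variable $x$, let $\Con(C,x)$ be the set of pairs $(a,b)$ such that two tuples of $C$ have the values $a$ and $b$ at $x$ and agree elsewhere. The constraint is \emph{rectangular} if for all $x$ and all $(a,b)\in\Con(C,x)$, changing the value at $x$ from $a$ to $b$ in any tuple of $C$ gives a tuple of $C$.

We call a congruence $\sigma$ on $D$ \emph{perfect} if there are a prime $p$ and a subuniverse $\zeta$ of $D\times D\times\mathbb Z_p$, where $\mathbb Z_p$ is a linear algebra, such that
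$$\{(a,b)\mid(a,b,0)\in\zeta\}=\sigma\qquad\text{and}\qquad\proj_{1,2}(\zeta)\supsetneq\sigma .$$

\medskip
\textbf{Instances.}
From now on the variables of a scope are distinct. (A repeated occurrence can be replaced by a new variable and an equality constraint.) For a set of variables $I$, the instance $\Theta|_I$ is obtained by projecting every constraint of $\Theta$ onto its variables from $I$; constraints without such variables are dropped.

A \emph{path} is a sequence $x_1,C_1,x_2,\dots,C_{l-1},x_l$ in which the scope of $C_i$ contains $x_i$ and $x_{i+1}$. Its \emph{relation} is the composition of the projections of the $C_i$ onto $(x_i,x_{i+1})$. The path is \emph{closed at $x$} if $x_1=x_l=x$. An instance is
\begin{itemize}
\item \emph{1-consistent} if all its relations are subdirect;
\item \emph{cycle-consistent} if it is 1-consistent and the relation of every closed path is reflexive;
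\item \emph{linked} if for every $x$ occurring in a constraint, every pair from $D_x^2$ lies in the relation of a path closed at $x$;
\item \emph{fragmented} if its constraints can be split into two nonempty groups with no common variable;
\item \emph{irreducible} if every instance formed from projections of its constraints is fragmented, or is linked, or has a subdirect solution set.
\end{itemize}

\textbf{Connected instances.}
This notion is used only to pass from one quoted result to another. A \emph{bridge} between congruences $\sigma_1$ and $\sigma_2$ on $D$ is a subuniverse $\rho$ of $D^4$ that is a union of products of two $\sigma_1$-blocks and two $\sigma_2$-blocks, satisfies $\proj_{1,2}(\rho)\supsetneq\sigma_1$ and $\proj_{3,4}(\rho)\supsetneq\sigma_2$, and has $(a_1,a_2)\in\sigma_1\Leftrightarrow(a_3,a_4)\in\sigma_2$ for all its tuples. Constraints $C_1$ and $C_2$ are \emph{adjacent} if for some common variable $x$ there is a bridge between $\Con(C_1,x)$ and $\Con(C_2,x)$ containing all constant tuples. An instance is \emph{connected} if its constraints are critical and rectangular and their adjacency graph is connected.

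\medskip
\textbf{Weaker constraints and expanded coverings.}
A constraint $C'$ is a \emph{consequence} of $C$ if all variables of $C'$ occur in $C$ and $C$ implies $C'$. It is \emph{weaker} than $C$ if in addition $C'$ does not imply $C$. An instance $\Omega$ is an \emph{expanded covering} of $\Theta$ via a mapping $S$ from the variables of $\Omega$ to the variables of $\Theta$ if $D_y=D_{S(y)}$ for all $y$ and every constraint $((y_1,\dots,y_k),\rho)$ of $\Omega$ satisfies one of two conditions:
\begin{enumerate}
\item[(i)] $S(y_1)=\dots=S(y_k)$ and $\rho$ contains all constant tuples;
\item[(ii)] $S(y_1),\dots,S(y_k)$ are distinct and $((S(y_1),\dots,S(y_k)),\rho)$ is a consequence of a constraint of $\Theta$.
\end{enumerate}
If $s$ solves $\Theta$, then $s\circ S$ solves $\Omega$. An expanded covering of an expanded covering of $\Theta$ is an expanded covering of $\Theta$.

\medskip
\textbf{Minimal linear reductions.}
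Put $L=\prod_x L_x$, the product over the variables of $\Theta$. An element $\alpha\in L$, called a \emph{minimal linear reduction}, chooses a $\lambda_x$-block $\alpha_x$ for every $x$. For an expanded covering $\Omega$ of $\Theta$ we put $\alpha_y=\alpha_{S(y)}$. A \emph{solution in $\alpha$} is a solution that gives every variable $y$ a value from $\alpha_y$. The set
$$\Lin(\Omega)=\{\alpha\in L\mid \Omega\text{ has a solution in }\alpha\}$$
is a subuniverse of $L$ and contains $\Lin(\Theta)$. This notation applies in particular to a single constraint $C$ of $\Theta$ and to $\Theta|_I$. We say that $\alpha$ is \emph{1-consistent for $\Omega$} if $\Omega$ is 1-consistent after every $D_y$ is restricted to $\alpha_y$.

\medskip
\textbf{Crucial instances.}
An instance is \emph{crucial in $\alpha$} if it has no solution in $\alpha$, its constraints have no dummy variables, and replacing any one constraint by all weaker constraints creates a solution in $\alpha$. Every instance without a solution in $\alpha$ can be weakened to a crucial one: delete dummy variables and make such replacements as long as no solution in $\alpha$ appears. Every constraint of the result is a consequence of an original constraint.

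\section{Algorithm}\label{Alg}

The algorithm decides whether an instance $\Theta$ with list oracles has a solution. It differs from the algorithms of \cite{ZhukJACM,ZhukInf} in three ways.
\begin{enumerate}
\item Apart from restrictions, projections, and quotients, nothing is done to the input relations. In Steps~\ref{StepPlus} and~\ref{StepTies} we weaken auxiliary binary constraints, called ties.
\item The weakened instance of Step~\ref{StepPlus} is solved over proper quotients of the domains. As a result, every recursive call decreases the maximal size of a domain.
\item The linear equations that come from non-linked parts of the instance are all found in advance, in Step~\ref{StepInit}. This is needed because the oracle constraints may be linked while the consequences of them that matter are not.
\end{enumerate}
Weakening along congruences comes from \cite{ZhukInf}. Passing to quotients in Step~\ref{StepPlus} is close to Bulatov's use of quotients by monoliths \cite{Bulatov}.

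\subsection{New parts}\label{NewParts}

\textbf{Derived oracles.}
Suppose $\rho\subseteq D_1\times\dots\times D_n$ has a list oracle. Restrict some coordinates of $\rho$ to subuniverses and then take the image under a mapping
$$(a_1,\dots,a_n)\mapsto(a_{i_1}/\sigma_1,\dots,a_{i_k}/\sigma_k),$$
where the $\sigma_j$ are congruences and the indices may repeat or be missing. A query to the new relation is answered by one query to $\rho$: at every coordinate, intersect the restriction with the preimages of the relevant lists. All relations in our recursive calls arise in this way from input relations or from explicit relations of arity at most 2.

\medskip
\textbf{Ties.}
For every constraint $C$ of $\Theta$ and every variable $x$ of $C$, introduce a new variable $x_C$ with domain $D_x$. Let $\widehat C$ be $C$ with every $x$ renamed to $x_C$. A \emph{tie} is a constraint $((x,x_C),\delta)$, where $\delta$ is a reflexive subuniverse of $D_x^2$. There are $O(N)$ ties. For a set of ties $T$ put
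$$\Theta_T=\{\widehat C\mid C\in\Theta\}\cup T .$$
Its variables are all $x$ and all $x_C$; a variable that occurs in no constraint takes arbitrary values. The mapping $x\mapsto x$, $x_C\mapsto x$ makes $\Theta_T$ an expanded covering of $\Theta$. If $T$ consists of all ties, then it contains the equalities, and $\Theta_T$ is equivalent to $\Theta$.

We call $T$ \emph{closed} if with every tie $((x,x_C),\delta)$ it contains all ties $((x,x_C),\delta')$ with $\delta'\supseteq\delta$. A tie is \emph{minimal in $T$} if it belongs to $T$ and no tie of $T$ on the same pair of variables has a strictly smaller relation. Removing a minimal tie from a closed set leaves a closed set.

\medskip
\textbf{Solving the instance without equalities.}
Let $T^+$ be the set of ties whose relation is a congruence other than the equality. Suppose $\Theta$ is 1-consistent. We decide whether $\Theta_{T^+}$ has a solution with $y=a$, for a given variable $y$ and $a\in D_y$, by one recursive call.

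For every variable $x$ of $\Theta$ and every congruence $\sigma$ on $D_x$ other than the equality, take a variable $x^\sigma$ with domain $D_x/\sigma$. Consider the constraints $\widehat C$ and the full unary constraints $x\in D_x$. Every variable of $\Theta_{T^+}$ occurs in exactly one of them. Restrict the one containing $y$ by $y=a$. Then replace each of them by its image, where a value $b$ of $x$ or $x_C$ is sent to the values $b/\sigma$ of all the variables $x^\sigma$. Images with empty scope are satisfied and are dropped.

The ties of $T^+$ say exactly that $x$ and all its copies give the same value to every $x^\sigma$. So the new instance has a solution if and only if $\Theta_{T^+}$ has a solution with $y=a$. Its length is $O(N)$, and its domains are proper quotients of the old ones.

\subsection{Cycle-consistency, strands, and affine subspaces}\label{Aux}

The procedures of this subsection adapt those of \cite{ZhukJACM,ZhukInf} to oracles.

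\medskip
\textbf{Checking cycle-consistency.}
With $O(N^2)$ queries we compute all unary and binary projections of the constraints. If a unary projection onto $x$ is not $D_x$, we reduce $D_x$ to it. Otherwise, for every $x$ we find all pairs $(y,P)$ such that $P$ is the relation of a path from $x$ to $y$. This is a search in a graph with $O(N)$ vertices. If we find a pair $(x,P)$ with $P$ not reflexive, we reduce $D_x$ to the subuniverse $\{a\mid(a,a)\in P\}$. No solution is lost. If no reduction is found, then $\Theta$ is cycle-consistent.

\medskip
\textbf{Strands.}
Suppose $\Theta$ is 1-consistent. Consider the graph whose vertices are the pairs $(x,\sigma)$, where $\sigma$ is a maximal congruence on $D_x$. Join $(x,\sigma)$ and $(y,\tau)$ if $x\ne y$ and the projection of some constraint onto $(x,y)$, taken modulo $\sigma$ and $\tau$, is the graph of a bijection $D_x/\sigma\to D_y/\tau$. The set of variables occurring in a connected component of this graph is called a \emph{strand}. (The word is borrowed from \cite{Bulatov}, where it denotes a related notion.) The sizes of all strands add up to $O(N)$.

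Let $I$ be a strand and $(x,\sigma)$ a vertex of its component. Once the $\sigma$-block of the value of $x$ in a solution of $\Theta|_I$ is known, the bijections along a spanning tree determine the $\tau$-block of the value of $y$ for every vertex $(y,\tau)$ of the component. This confines every variable of $I$ to a proper subuniverse of its domain. Hence we can decide $\Theta|_I$, with any of its variables restricted to subuniverses, by at most $|A|$ recursive calls on smaller domains.

\medskip
\textbf{Affine subspaces.}
Let $W$ be a subuniverse of $L$. Let $V\subseteq L$ be a known affine subspace, written as $v+\langle g_1\rangle\oplus\dots\oplus\langle g_k\rangle$, where the $g_i$ have prime orders and $k=O(N)$. Intersections of known affine subspaces and such decompositions are computed by Gaussian elimination, separately for each prime. We need three procedures.

\begin{enumerate}
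\item[(L1)] We have $V\subseteq W$ if and only if $W$ contains $v,v+g_1,\dots,v+g_k$. So $O(N)$ membership tests either confirm that $V\subseteq W$ or give a point of $V\setminus W$.

\item[(L2)] Suppose $\beta\in V\setminus W$ and $V\cap W$ is empty or a hyperplane of $V$. A hyperplane avoiding $\beta$ has the form $\{\beta+g\mid\chi(g)=1\}$, where $\chi$ is a group homomorphism from $V-\beta$ onto some $\mathbb Z_p$. Test all points $\beta+jg_i$ for membership in $W$. If no test succeeds, then $V\cap W=\varnothing$. Otherwise $p$ is the order of any $g_i$ with a successful test, $\chi(g_i)=j^{-1}$ if $\beta+jg_i\in W$, and $\chi(g_i)=0$ if there is no such $j$. So $O(N)$ membership tests compute $V\cap W$.

\item[(L3)] Suppose $W$ depends only on $n$ coordinates, and we can test whether given values of some of these coordinates extend to a point of $W$. We ignore the other coordinates. Find a point $u\in W$ coordinate by coordinate, or learn that $W$ is empty. For every $i\le n$ and every value $b$, find in the same way a point $u^{i,b}\in W$ beginning with $(u_1,\dots,u_{i-1},b)$, if there is one. The differences $u^{i,b}-u$ generate the group $W-u$, because subtracting one of them from a nonzero element of this group clears its first nonzero coordinate and keeps the earlier ones zero. So $O(n^2)$ tests compute $W$.
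\end{enumerate}

\subsection{Main part}\label{MainPart}

Steps~\ref{StepCycle}--\ref{StepPC} may reduce a domain to a proper subuniverse. Whenever this happens, we restrict the constraints accordingly and return to Step~\ref{StepBase}. If a domain becomes empty, we answer ``no''.

\begin{step}\label{StepBase}
If every domain has one element, ask one query per constraint and return the answer.
\end{step}

\begin{step}\label{StepCycle}
Check cycle-consistency, and reduce a domain if the check fails.
\end{step}

\begin{step}\label{StepStrand}
For every strand $I$ and every $x\in I$, compute the set of values of $x$ in solutions of $\Theta|_I$. If it is not $D_x$, reduce $D_x$ to it.
\end{step}

\begin{step}\label{StepPlus}
For every variable $y$ of $\Theta_{T^+}$, where $y$ is $x$ or $x_C$, compute the set of values of $y$ in solutions of $\Theta_{T^+}$. If it is not $D_x$, reduce $D_x$ to it.
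\end{step}

These steps lose no solutions, since $\Theta|_I$ and $\Theta_{T^+}$ are expanded coverings of $\Theta$. Now $\Theta$ is cycle-consistent and, by Lemma~\ref{inherit}, irreducible. By Theorem~\ref{safe}, the next two steps preserve the existence of a solution.

\begin{step}\label{StepAbs}
If some $D_x$ has a nontrivial binary absorbing subuniverse or a nontrivial center, reduce $D_x$ to it.
\end{step}

\begin{step}\label{StepPC}
If some $D_x$ has a proper congruence with a polynomially complete quotient, reduce $D_x$ to one of its blocks.
\end{step}

By Theorem~\ref{fourcases}, the congruence $\lambda_x$ is now proper whenever $|D_x|>1$. Hence one recursive call on smaller domains tests whether a given $\alpha$ belongs to $\Lin(\Theta)$ or to $\Lin(\Theta_T)$. From here on $\Theta$ does not change. We maintain a set $V$, which is empty or an affine subspace, such that $\Lin(\Theta)\subseteq V\subseteq L$.

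\begin{step}\label{StepInit}
Using (L3), compute $\Lin(C)$ for every constraint $C$ and $\Lin(\Theta|_I)$ for every strand $I$. Let $V$ be the intersection of all these sets.
\end{step}

A test in (L3) restricts some variables $x$ to $\lambda_x$-blocks. It costs one query for a constraint and at most $|A|$ recursive calls for a strand.

\begin{step}\label{StepTest}
If $V=\varnothing$, answer ``no''. Otherwise check by (L1) whether $V\subseteq\Lin(\Theta)$. If so, answer ``yes''.
\end{step}

\begin{step}\label{StepTies}
Let $T$ be the set of all ties. Go through the ties once, in order of nondecreasing size of their relations. If the current tie $t$ is minimal in $T$ and (L1) shows that $V\not\subseteq\Lin(\Theta_{T\setminus\{t\}})$, remove $t$ from $T$.
\end{step}

Throughout this step $T$ is closed and $V\not\subseteq\Lin(\Theta_T)$. Suppose $t$ is minimal in the final set $T$. The smaller ties on the same variables were considered before $t$ and were removed, so $t$ was already minimal when it was considered. Since it was kept, and later removals only weaken the instance, we have $V\subseteq\Lin(\Theta_{T\setminus\{t\}})$. Thus Theorem~\ref{hyperplane} applies, and $V\cap\Lin(\Theta_T)$ is empty or a hyperplane of $V$.

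\begin{step}\label{StepCut}
Find a point of $V\setminus\Lin(\Theta_T)$ by (L1) and compute $V\cap\Lin(\Theta_T)$ by (L2). Replace $V$ by this set and go to Step~\ref{StepTest}.
\end{step}

Since $\Lin(\Theta)\subseteq\Lin(\Theta_T)$, the inclusion $\Lin(\Theta)\subseteq V$ is preserved. Therefore both answers in Step~\ref{StepTest} are correct.

The recursive calls are of three kinds. They pass to blocks of maximal congruences (Steps~\ref{StepStrand} and~\ref{StepInit}), to proper quotients (Step~\ref{StepPlus}), or to blocks of the congruences $\lambda_x$ (Steps~\ref{StepTest}--\ref{StepCut}). Each of them decreases the maximal size of a domain. By induction on this size the algorithm is correct, once the statements cited above are established.

\section{Correctness of the Algorithm}\label{Corr}

\subsection{The depth of the recursion and the number of queries}

\begin{lem}\label{count}
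Suppose an instance has length $N$ and all its domains have at most $d$ elements. Then the algorithm makes $O(N^{3d-2})$ queries and $O(N^{3d+c'})$ other steps, where $c'$ is an absolute constant.
\end{lem}

\begin{proof}
The recursion has at most $d$ levels. A recursive call multiplies the length by at most a constant, so all instances have length $O(N)$. A query at any level is translated, in time $O(N)$, into at most one query to an input oracle.

Consider one call. It reduces a domain $O(N)$ times. Each pass through Steps~\ref{StepBase}--\ref{StepPC} makes $O(N^2)$ queries and $O(N)$ recursive calls. Step~\ref{StepInit} makes $O(N^2)$ queries and calls, because the sizes of the scopes and of the strands add up to $O(N)$. Step~\ref{StepCut} at least halves $|V|$, so Steps~\ref{StepTest}--\ref{StepCut} are repeated $O(N)$ times. Each repetition runs (L1) $O(N)$ times and (L2) at most once, which gives $O(N^2)$ recursive calls. In total, one call makes $O(N^3)$ queries and $O(N^3)$ recursive calls. The rest of its work is graph search and Gaussian elimination, and is bounded by a polynomial of absolute degree.

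Hence there are $O(N^{3j})$ calls at depth $j$. A call at depth $d-1$ has one-element domains and makes $O(N)$ queries. Summing over the levels gives the bounds.
\end{proof}

\subsection{Reducing a domain}

All results quoted in Section~\ref{Corr} are due to Zhuk and are proved in \cite{ZhukJACM}; see also \cite{ZhukSimple}. We give the numbers under which they are collected in \cite{ZhukInf}.

\begin{thm}[{\cite[Theorem 4.4]{ZhukInf}}]\label{fourcases}
Every domain with more than one element has a nontrivial binary absorbing subuniverse, or a nontrivial center, or a proper congruence whose quotient is polynomially complete or is isomorphic to $(\mathbb Z_p;x_1+\dots+x_m)$ for a prime $p$.
\end{thm}

\begin{thm}[{\cite[Theorems 4.8--4.10]{ZhukInf}}]\label{safe}
Let $\Theta$ be a cycle-consistent irreducible instance that has a solution. Then it has a solution with $x\in B$ in each of the following cases:
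\begin{enumerate}
\item $B$ is a nontrivial binary absorbing subuniverse or a nontrivial center of $D_x$;
\item no domain of $\Theta$ has a nontrivial binary absorbing subuniverse or a nontrivial center, and $B$ is a block of a proper congruence on $D_x$ with a polynomially complete quotient.
\end{enumerate}
\end{thm}

The next two lemmas restate the irreducibility test of \cite{ZhukJACM} for strands and expanded coverings. We prove them because we also use the first one for a different purpose.

\begin{lem}\label{strand}
Let $\Omega$ be an expanded covering of a cycle-consistent instance $\Theta$ via $S$, and let every variable of $\Omega$ occur in a constraint. Then $\Omega$ is cycle-consistent. If $\Omega$ is neither fragmented nor linked, then the image of $S$ lies in a strand $I$ of $\Theta$, and so $\Omega$ is an expanded covering of $\Theta|_I$.
\end{lem}

\begin{proof}
Every relation of $\Omega$ contains all constant tuples or contains a projection of a subdirect relation. So it is subdirect. Take a closed path in $\Omega$, apply $S$, and delete the steps whose two ends have the same image. The deleted steps have reflexive relations, and the relation of every other step contains the relation of a step in $\Theta$. Hence the relation of the path is reflexive, and $\Omega$ is cycle-consistent.

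Suppose $\Omega$ is neither fragmented nor linked. Consider the graph on the pairs $(y,a)$, $a\in D_y$, in which $(y,a)$ and $(y',b)$ are joined if the projection of some constraint onto $(y,y')$ contains $(a,b)$. Let $Q$ be the set of its components, and let $h_y(a)$ be the component of $(y,a)$. Since $\Omega$ is 1-consistent and not fragmented, every $h_y\colon D_y\to Q$ is surjective. Since $\Omega$ is not linked, $|Q|>1$.

The kernel of $h_y$ is the union of the relations of all paths closed at $y$. These relations are reflexive, so the relation of a concatenation contains the relations of its parts. Thus the kernel is the relation of a single path, and hence a congruence. If $\delta$ is the projection of a constraint onto $(y,y')$, then $\delta$ is a subdirect subuniverse and $h_y(a)=h_{y'}(b)$ for all $(a,b)\in\delta$. Hence $h_y$ and $h_{y'}$ induce the same operation on $Q$. As $\Omega$ is not fragmented, all $h_y$ are homomorphisms onto one algebra $Q$. Factoring $Q$ by a maximal congruence, we may assume that the kernel $\sigma_y$ of every $h_y$ is a maximal congruence on $D_y$. The equality $h_y(a)=h_{y'}(b)$ still holds on every such $\delta$.

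Let $y\neq y'$ occur in a common constraint of $\Omega$. If it is of type (i), then $h_y=h_{y'}$, so $(S(y),\sigma_y)=(S(y'),\sigma_{y'})$. If it is of type (ii), then the projection of some constraint of $\Theta$ onto $(S(y),S(y'))$ is subdirect and is contained in $\{(a,b)\mid h_y(a)=h_{y'}(b)\}$. Modulo $\sigma_y$ and $\sigma_{y'}$ this projection is the graph of a bijection, so the vertices $(S(y),\sigma_y)$ and $(S(y'),\sigma_{y'})$ are joined in the graph defining the strands. Since $\Omega$ is not fragmented, all vertices $(S(y),\sigma_y)$ lie in one component.
\end{proof}

\begin{lem}\label{inherit}
Suppose $\Theta$ is cycle-consistent and $\Theta|_I$ has a subdirect solution set for every strand $I$. Then every expanded covering of $\Theta$, including $\Theta$ itself, is cycle-consistent and irreducible.
\end{lem}

\begin{proof}
Cycle-consistency follows from Lemma~\ref{strand}. An instance $\Omega$ formed from projections of the constraints of an expanded covering is again an expanded covering of $\Theta$. If it is neither fragmented nor linked, then by Lemma~\ref{strand} it is an expanded covering of some $\Theta|_I$. The solutions of $\Theta|_I$ then give solutions of $\Omega$ with every value of every variable.
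\end{proof}

\subsection{Finding a new linear equation}

We need two more quoted results.

\begin{thm}[{\cite[Theorems 4.14 and 4.15]{ZhukInf}}]\label{crucial}
Let $\Omega$ be a cycle-consistent irreducible instance, none of whose domains has a nontrivial binary absorbing subuniverse or a nontrivial center. Let $\beta$ be a minimal linear reduction that is 1-consistent for $\Omega$, and let $\Omega$ be crucial in $\beta$. Then
\begin{enumerate}
\item every relation of $\Omega$ is critical and has the parallelogram property;
\item if $\Omega$ is not connected, then some expanded covering of $\Omega$ is crucial in $\beta$ and contains a linked connected subinstance whose solution set is not subdirect.
\end{enumerate}
\end{thm}

\begin{lem}[{\cite[Lemmas 4.12, 4.16, and 4.17]{ZhukInf}}]\label{perfect}
In a cycle-consistent linked connected instance, $\Con(C,x)$ is a perfect congruence for every constraint $C$ and every variable $x$ of $C$.
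\end{lem}

The following fact also belongs to the theory of linear subuniverses in \cite{ZhukJACM}. We include a short direct proof.

\begin{lem}\label{subdirect}
Let $\rho\subseteq D_1\times\dots\times D_n$ be a subdirect subuniverse, and suppose no $D_i$ has a nontrivial binary absorbing subuniverse. For every $i$, let $\lambda_i$ be the least congruence on $D_i$ with a linear quotient, and let $B_i$ be a block of $\lambda_i$. Then $\rho\cap(B_1\times\dots\times B_n)$ is empty or is subdirect in $B_1\times\dots\times B_n$.
\end{lem}

\begin{proof}
By symmetry it suffices to consider the first coordinate. Put $G=D_2/\lambda_2\times\dots\times D_n/\lambda_n$ and, for $a\in D_1$,
$$Q_a=\{(b_2/\lambda_2,\dots,b_n/\lambda_n)\mid(a,b_2,\dots,b_n)\in\rho\}.$$
This is a nonempty subuniverse of $G$, so it is a coset of a subgroup $K_a$. Since $w$ preserves $\rho$,
\begin{equation}\label{sum}
Q_{a_1}+\dots+Q_{a_m}\subseteq Q_{w(a_1,\dots,a_m)} .
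\end{equation}
In particular, $K_{a_j}\subseteq K_{w(a_1,\dots,a_m)}$ for every $j$. Choose $K$ maximal among the subgroups $K_a$ and put $B=\{a\mid K_a=K\}$. Then $w(a_1,\dots,a_m)\in B$ whenever some $a_j\in B$. So $B$ is a nonempty binary absorbing subuniverse, with the term $w(x,y,\dots,y)$, and therefore $B=D_1$.

Now both sides of \eqref{sum} are cosets of $K$, so they are equal. Hence $a\mapsto Q_a$ is a homomorphism from $D_1$ to the linear algebra $G/K$, and its kernel contains $\lambda_1$. Thus, if $(B_2,\dots,B_n)\in Q_a$ for one $a\in B_1$, then this holds for all $a\in B_1$.
\end{proof}

We come to the main statement of this section. It plays the role of \cite[Theorem 4.19]{ZhukInf}, and the use of an additional variable over $\mathbb Z_p$ in its proof is Zhuk's. The difference is that the minimality condition concerns only the ties. The constraints $\widehat C$ may be very far from crucial; we weaken them in the proof, but the algorithm never does.

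\begin{thm}\label{hyperplane}
Suppose that
\begin{enumerate}
\item $\Theta$ is cycle-consistent, and $\Theta|_I$ has a subdirect solution set for every strand $I$;
\item no domain of $\Theta$ has a nontrivial binary absorbing subuniverse or a nontrivial center;
\item $\Theta_{T^+}$ has a subdirect solution set;
\item $V\subseteq L$ is an affine subspace contained in $\Lin(C)$ for every constraint $C$ of $\Theta$ and in $\Lin(\Theta|_I)$ for every strand $I$;
\item $T$ is a closed set of ties and $V\not\subseteq\Lin(\Theta_T)$;
\item $V\subseteq\Lin(\Theta_{T\setminus\{t\}})$ for every tie $t$ that is minimal in $T$.
\end{enumerate}
Then $V\cap\Lin(\Theta_T)$ is empty or is a hyperplane of $V$.
\end{thm}

\begin{proof}
Choose $\beta\in V\setminus\Lin(\Theta_T)$. By condition 4, every constraint of $\Theta$ has a tuple in $\beta$. So by condition 2 and Lemma~\ref{subdirect}, $\beta$ is 1-consistent for $\Theta$. It is then 1-consistent for every expanded covering of $\Theta$, as is seen directly from (i) and (ii). By Lemma~\ref{inherit}, all these coverings are cycle-consistent and irreducible. Hence Theorem~\ref{crucial} applies to every expanded covering of $\Theta$ that is crucial in $\beta$.

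Weaken $\Theta_T$ to an instance $\Theta'$ that is crucial in $\beta$, and discard the variables that occur in no constraint of $\Theta'$. Then $\Theta'$ is an expanded covering of $\Theta_T$, and hence of $\Theta$. Ties are subdirect, so a consequence of a tie that has no dummy variables is a tie on the same pair of variables. As $T$ is closed, every constraint of $\Theta'$ is either a tie from $T$ or a consequence of some $\widehat C$.

\medskip
\emph{Claim 1. The instance $\Theta'$ is linked.}

It is not fragmented. Otherwise one of its two parts would have no solution in $\beta$, and weakening a constraint of the other part could not create one. If $\Theta'$ were not linked, then by Lemma~\ref{strand} it would be an expanded covering of $\Theta|_I$ for some strand $I$. By condition 4, $\Theta|_I$ has a solution in $\beta$. This would give a solution of $\Theta'$ in $\beta$, a contradiction.

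\medskip
\emph{Claim 2. The relation of some minimal tie of $T$ is a perfect congruence.}

Suppose first that $\Theta'$ is connected. The constraints $\widehat C$ have disjoint scopes and each has a tuple in $\beta$, so $T\neq\varnothing$. Take any minimal tie $t=((x,x_C),\sigma)$ of $T$. It belongs to $\Theta'$. Otherwise every constraint of $\Theta'$ would follow from $\Theta_{T\setminus\{t\}}$, which has a solution in $\beta$ by condition~6. By Theorem~\ref{crucial}(1), the reflexive relation $\sigma$ has the parallelogram property. Hence $\sigma$ is a congruence and $\Con(t,x)=\sigma$. By Claim 1 and Lemma~\ref{perfect}, $\sigma$ is perfect.

Suppose now that $\Theta'$ is not connected. By Theorem~\ref{crucial}(2), there is an expanded covering $\Theta''$ of $\Theta'$ that is crucial in $\beta$ and contains a linked connected subinstance $\Omega$ whose solution set is not subdirect. Regard $\Theta''$ as an expanded covering of $\Theta_T$ via a mapping $S$. The constraints of $\Theta''$ have no dummy variables. So every constraint of $\Omega$ is of one of three kinds:
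\begin{itemize}
\item $S$ identifies all its variables, and it contains all constant tuples;
\item $S$ turns it into a consequence of some $\widehat C$;
\item $S$ turns it into a tie from $T$.
\end{itemize}
By Theorem~\ref{crucial}(1) applied to $\Theta''$, the relation of a constraint of the third kind is a congruence. If none of these congruences were the equality, then $\Omega$ would be an expanded covering of $\Theta_{T^+}$, and by condition 3 its solution set would be subdirect. Hence $\Omega$ has a constraint that $S$ turns into a tie $t=((x,x_C),\sigma)\in T$ in which $\sigma$ is the equality on $D_x$. Such a tie is minimal in $T$. The instance $\Omega$ is cycle-consistent, linked, and connected, so $\sigma$ is perfect by Lemma~\ref{perfect}. This proves Claim 2.

\medskip
Let $t=((x,x_C),\sigma)$ be the tie from Claim 2, and let $\zeta\subseteq D_x\times D_x\times\mathbb Z_p$ witness that $\sigma$ is perfect. Let $W$ be the set of all pairs $(\alpha,z)\in V\times\mathbb Z_p$ such that $\Theta_{T\setminus\{t\}}$ has a solution $s$ in $\alpha$ with $(s(x),s(x_C),z)\in\zeta$. Then $W$ is a subuniverse of $V\times\mathbb Z_p$, and by the choice of $\zeta$,
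$$V\cap\Lin(\Theta_T)=\{\alpha\mid(\alpha,0)\in W\}.$$
The relation $\proj_{1,2}(\zeta)$ is a subuniverse of $D_x^2$ that strictly contains $\sigma$. Since $T$ is closed, the tie $((x,x_C),\proj_{1,2}(\zeta))$ belongs to $T\setminus\{t\}$. So for every solution $s$ of $\Theta_{T\setminus\{t\}}$ there is $z$ with $(s(x),s(x_C),z)\in\zeta$. By condition 6, $W$ projects onto $V$.

Thus $W$ is either all of $V\times\mathbb Z_p$ or the graph of an affine mapping $f\colon V\to\mathbb Z_p$. Condition 5 excludes the first possibility and shows that $f$ is not identically zero. Therefore $V\cap\Lin(\Theta_T)=f^{-1}(0)$ is empty or is a hyperplane of $V$.
\end{proof}

In Step~\ref{StepCut}, conditions 1--3 of Theorem~\ref{hyperplane} hold because Steps~\ref{StepCycle}--\ref{StepAbs} found no reduction. Condition 4 holds by Step~\ref{StepInit}, since $V$ only decreases afterwards. Conditions 5 and 6 were checked after Step~\ref{StepTies}. This completes the proof that the algorithm is correct.

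\section{Proofs of the Main Theorems}\label{Final}

\subsection{Arbitrary WNUs and encodings}

Fix a prime $q>|A|$. By the theorem of Barto and Kozik \cite{BK}, every idempotent WNU on a set of size less than $q$ generates a $q$-ary \emph{cyclic} operation, that is, an operation invariant under cyclic shifts of its arguments. A cyclic operation is a WNU.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that a special WNU preserving the relations is known. Singletons are subuniverses, so we can find a solution by fixing the variables one at a time. This takes $O(N)$ runs of the algorithm of Section~\ref{Alg}, and by Lemma~\ref{count} stays within the stated bounds.

Now let $u$ be any WNU preserving the relations. Put $g(x)=u(x,\dots,x)$, choose $k\ge1$ with $g^{2k}=g^k$, and put $A'=g^k(A)$. The mapping $g^k$ sends solutions to solutions with values in $A'$. The restriction of $g^{2k-1}\circ u$ to $A'$ is an idempotent WNU on $A'$, and it preserves the restrictions of the relations to $A'$. Hence these restrictions are preserved by an idempotent $q$-ary cyclic operation $f$ on $A'$.

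There are finitely many pairs $(A',f)$ consisting of a subset of $A$ and an idempotent $q$-ary cyclic operation on it. For each pair fix a special WNU in $\Clo(f)$, and run the corresponding search algorithm on the instance restricted to $A'$. Abort a run if it exceeds its bounds or reaches an undefined step. Check every returned assignment by one query per constraint. If the instance has a solution, then the run for the right pair finds one. If it has none, then no assignment passes the check.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
If a WNU preserves $\Gamma$, apply Theorem~\ref{main} and answer the queries from the codes. In every case the problem is in NP, since an assignment is verified by queries with singleton lists.

Suppose no WNU preserves $\Gamma$. In the notation of the previous proof, a language preserved by a WNU is also preserved by the $q$-ary WNU $f(g^k(x_1),\dots,g^k(x_q))$. There are finitely many $q$-ary WNUs on $A$, and each of them violates some relation of $\Gamma$. So some finite $\Gamma_0\subseteq\Gamma$ is preserved by no WNU. By Theorem~\ref{known}, $\CSP(\Gamma_0)$ is NP-complete; this direction goes back to \cite{BJK,MM}. Fixing a code for each relation of $\Gamma_0$ reduces $\CSP(\Gamma_0)$ to our problem.

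It remains to check the listed encodings. Let $B_1,\dots,B_n$ be nonempty lists. For a table or a union of products we inspect the tuples or the products one by one. For a decision diagram, or a nondeterministic automaton unrolled into $n$ layers, we delete the transitions that read a letter outside $B_i$ at position $i$ and test reachability. For a context-free grammar we test whether its language meets the regular language $B_1B_2\cdots B_n$, which takes polynomial time. A DNNF circuit \cite{Darwiche} is built from atoms $x_i=a$ by disjunctions and by conjunctions of subcircuits with disjoint sets of variables. We make the atom $x_i=a$ true when $a\in B_i$ and evaluate the circuit; by disjointness, the result is the answer to the query.
\end{proof}

\subsection{Lower bounds}

We use the following result of \cite{BJ,MM}: a finite idempotent algebra without a WNU term operation has a subalgebra with a two-element quotient all of whose operations are projections.

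\begin{proof}[Proof of Theorem~\ref{lower}]
Choose a unary $e\in\Clo(F)$ whose range $E=\{e_1,\dots,e_k\}$ is as small as possible. Passing to a power, we may assume $e\circ e=e$. Let $H$ be the set of those restrictions to $E$ of operations $e\circ f$, $f\in\Clo(F)$, that are idempotent. This is a clone on $E$. It contains no WNU, since a WNU $h\in H$ would give the WNU $h(e(x_1),\dots,e(x_r))$ in $\Clo(F)$. So there are a subuniverse $B$ of $(E;H)$ and a homomorphism $\pi$ from $B$ onto an algebra on $\{0,1\}$ whose operations are projections.

For $P\subseteq\{0,1\}^n$, let $\rho_P\subseteq A^{k+n}$ be the closure under $F$ of the set of tuples $(e_1,\dots,e_k,\mathbf b)$ with $\mathbf b\in B^n$ and $\pi(\mathbf b)\in P$. We claim that $\rho_P\cap\rho_Q\neq\varnothing$ if and only if $P\cap Q\neq\varnothing$.

One direction is clear. For the other, take a tuple in $\rho_P\cap\rho_Q$. Its first $k$ entries are $g(e_1),\dots,g(e_k)$ for some unary $g\in\Clo(F)$. By the minimality of $E$, the mapping $e\circ g$ permutes $E$. Applying $e$ and then a suitable power of $e\circ g$, we obtain a tuple $(e_1,\dots,e_k,\mathbf c)\in\rho_P\cap\rho_Q$ with $\mathbf c\in E^n$. An operation $f\in\Clo(F)$ that produces this tuple from generators of $\rho_P$ is idempotent on $E$. So $\mathbf c$ is obtained from the corresponding tuples $\mathbf b$ by the restriction of $e\circ f$, which lies in $H$. Hence $\mathbf c\in B^n$ and $\pi(\mathbf c)\in P$. In the same way $\pi(\mathbf c)\in Q$, which proves the claim.

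We finish with the standard fooling set argument. Let $\overline P$ be the complement of $P$. The instance $\rho_P(\mathbf x)\wedge\rho_{\overline P}(\mathbf x)$ has no solution. Suppose the algorithm receives the same sequence of answers on the instances for $P$ and for $Q$, where $P\not\subseteq Q$. Then it receives this sequence also on $\rho_P(\mathbf x)\wedge\rho_{\overline Q}(\mathbf x)$ and answers ``no'', although $P\cap\overline Q\ne\varnothing$. So the $2^{2^n}$ sets $P$ lead to different leaves of the binary decision tree of the algorithm, and this tree has depth at least $2^n$.
\end{proof}

Finally, list queries cannot be replaced in Theorem~\ref{main} by queries about partial assignments, that is, by queries in which every list is a singleton or the whole of $A$. Let $A=\{0,1,2\}$, let $\rho\subseteq A^n$ consist of the tuples containing $0$, and put $\rho_{\mathbf a}=\rho\cup\{\mathbf a\}$ for $\mathbf a\in\{1,2\}^n$. All these relations, and the unary relation $\{1,2\}$, are preserved by the WNU $\min(x,y)$. Together with the constraints $x_i\in\{1,2\}$, the relation $\rho_{\mathbf a}$ gives a satisfiable instance and $\rho$ gives an unsatisfiable one. The only partial assignment that distinguishes $\rho_{\mathbf a}$ from $\rho$ is $\mathbf a$ itself, so $2^n$ such queries are necessary.

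\end{document}
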